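\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\newcommand{\eps}{\epsilon}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\title[A sum-product estimate in all finite fields]{A sum-product estimate with exponent $75/58$ in all finite fields}
\author{Claude}
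\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a set of nonzero elements of a finite field which meets each dilate of each subfield $G$ in at most $|G|^{1/2}$ elements. We prove that, uniformly in the field,
$$\max\{|A+A|,|A\cdot A|\}\gg_\eps|A|^{75/58-\eps}.$$
This improves the exponent $12/11$ of Li and Roche-Newton. It also exceeds Lewko's exponent $49/38$, which requires large characteristic. The main step is an essentially sharp bound of Szemer\'edi--Trotter type for the equation $w+x=yz$, valid in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

For a subset $A$ of a finite field $F$ of characteristic $p$, write
$$A+A=\{a+b:a,b\in A\},\qquad A\cdot A=\{ab:a,b\in A\}.$$
The sum-product problem asks how large one of these sets must be. Bourgain, Katz and Tao \cite{BKT} proved growth by a power in prime fields, and Garaev \cite{Ga} made the power explicit. In other fields one has to exclude sets which concentrate on a dilate of a subfield. Under a condition of this kind Katz and Shen \cite{KS} reached the exponent $20/19$, and Li and Roche-Newton \cite{LRN} then proved the following.

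\begin{theorem}\label{thm:LRN}
Let $A\subset F^*$ satisfy
\begin{equation}\label{hyp}
|A\cap cG|\leq|G|^{1/2}\quad\text{for every subfield $G$ of $F$ and every $c\in F$.}
\end{equation}
If $|A|\geq2$, then $\max\{|A+A|,|A\cdot A|\}\gg|A|^{12/11}(\log|A|)^{-5/11}$.
\end{theorem}

Variants appear in \cite{RN,Mo}, but to our knowledge the exponent has not been improved in this generality. Much more is known when $A$ is small in terms of the characteristic. There Roche-Newton, Rudnev and Shkredov \cite{RRS} obtained $6/5$, and Mohammadi and Stevens \cite{MS} obtained $5/4$. Recently Lewko \cite{Le} showed that $m$ points and $n$ lines have $O((mn)^{2/3}+m+n+mn/p)$ incidences; see also the independent work of Miao and Xie \cite{MX}. He deduced the next result, as well as the exponent $52/41-\eps$ for $|A|\leq p^{41/71}$.

\begin{theorem}\label{thm:Lewko}
If $|A|\leq p^{1/3}$, then $\max\{|A+A|,|A\cdot A|\}\gg_\eps|A|^{49/38-\eps}$.
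\end{theorem}

Because of the term $mn/p$, this approach says nothing in a field such as $\mathbb{F}_{2^n}$. Our main result improves both theorems for finite fields.

\begin{theorem}\label{thm:main}
Let $F$ be any finite field and let $A\subset F^*$ satisfy \eqref{hyp}. Then, for every $\eps>0$,
$$\max\{|A+A|,|A\cdot A|\}\gg_\eps|A|^{75/58-\eps}.$$
\end{theorem}

For comparison, $12/11=1.090\ldots$, $49/38=1.289\ldots$ and $75/58=1.293\ldots$. The new ingredient is an incidence bound in which \eqref{hyp} takes the place of any condition on $p$.

\begin{theorem}\label{thm:inc}
Let $F$ be any finite field, let $A\subset F^*$ satisfy \eqref{hyp}, and let $A_1,A_2,A_3,A_4\subset F$. The number $T$ of quadruples $(w,x,y,z)\in A_1\times A_2\times A_3\times A_4$ with
$$w+x=yz\in A$$
satisfies $T\ll_\eps(|A_1||A_2||A_3||A_4|)^{2/3+\eps}$ for every $\eps>0$.
\end{theorem}

Theorem \ref{thm:main} follows from this by arguments developed for the real numbers by Shakan \cite{Sh} and Cushman \cite{Cu}. In particular, the small gain from $49/38$ to $75/58$ is due to Cushman's argument.

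\subsection{Some remarks concerning Theorems \ref{thm:main} and \ref{thm:inc}}

Both exponents in Theorem \ref{thm:inc} are best possible. For $2/3$, work in a large prime field with $A=\{1,\dots,n^2\}$, $A_1=A_2=\{-n^2,\dots,n^2\}$ and $A_3=A_4=\{1,\dots,n\}$. For the $1/2$ in \eqref{hyp}, let $g$ generate $\mathbb{F}_p^*$ and take $A=\{g,\dots,g^{2n}\}$, $A_1=A_2=\mathbb{F}_p$ and $A_3=A_4=\{g,\dots,g^n\}$. Then $T=pn^2$, which exceeds $(pn)^{4/3}$ by a power of $p$ when $n$ is of order $p^\theta$ with $1/2<\theta<1$.

We do not claim that $75/58$ is optimal, and we do not prove an incidence bound for arbitrary sets of points and lines. The proof uses an ultraproduct, so it gives no explicit dependence of the constants on $\eps$.

\subsection{Notation}

The constants implied by $\ll$, $\gg$ and $O(\cdot)$ never depend on the field. We write $X\lesssim Y$ if $X\ll_\eps n^\eps Y$ for every $\eps>0$, where $n$ is the size of the set under discussion. A variable used as a subscript denotes a partial derivative.

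\section{Preliminary results}

For a subset $S$ of a finite abelian group, put
$$\|S\|=\max_{U,V\neq\emptyset}\frac{|\{(u,v)\in U\times V:u+v\in S\}|}{(|U||V|)^{2/3}}.$$
This quantity is subadditive in $S$. The numerator is at most $|S|(|U||V|)^{1/2}$, so for nonempty $S$ any extremal pair has $|U||V|\leq|S|^6$.

The first lemma is Cushman's refinement \cite{Cu} of an argument of Rudnev and Stevens \cite{RS}. It is stated for real sets in \cite[Lemma 5.1]{ZWZ}. We repeat the proof to show that it works in any finite abelian group.

\begin{lemma}\label{lem:cushman}
If $|S|=n\geq2$, then $|S+S|^{29}\|S\|^{51}\gtrsim n^{63}$.
\end{lemma}

\begin{proof}
Put $M=\|S\|^3$ and $Q=|S+S|$. By the definition of $\|S\|$, the set on which $1_S*1_U\geq t$ has at most $M|U|^2/t^3$ elements. Dyadic decomposition therefore gives
\begin{equation}\label{young}
\|1_B*\phi\|_3\lesssim M^{1/3}\|\phi\|_{3/2}
\end{equation}
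whenever $B\subset S$ and $\phi$ takes values in $\{0,\dots,n\}$. Let $r_B(d)$ count the representations of $d$ as a difference of two elements of $B$, and let $E_k(B)=\sum_d r_B(d)^k$. Then $E_3(B)\lesssim Mn^2$.

Let $L=\lceil3\log_2n\rceil+1$. Call an element of $B+B$ popular if it has at least $|B|^2/(8LQ)$ representations. Let $B'$ consist of those $b\in B$ for which at least three quarters of $b+B$ is popular. Then $|B\setminus B'|\leq|B|/(2L)$. Iterate $B\mapsto B'$, starting from $S$. Since $E_{12/7}$ cannot halve $L$ times in a row, we find $B$ with $|B|\geq n/2$ and $E_{12/7}(B')\geq E/2$, where $E=E_{12/7}(B)$. Choose $\Delta\geq1$ and a set $D$ on which $r_{B'}\geq\Delta$, with $E\lesssim\Delta^{12/7}|D|$.

There are at least $\Delta|D||B|/2$ triples $(b_1,b_2,b)\in B^3$ with $b_1-b_2\in D$ and both $b_1+b$ and $b_2+b$ popular. At most $E_3(B)$ pairs of triples give the same pair of sums. By Cauchy--Schwarz, popularity and H\"older's inequality,
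\begin{align*}
\Delta^2|D|^2&\lesssim MQ^2n^{-4}\,|\{(b_1,\dots,b_4)\in B^4:b_1+b_2-b_3-b_4\in D\}|\\
&\leq MQ^2n^{-4}\,\|1_B*r_B\|_3\,\|1_B*1_D\|_{3/2}.
\end{align*}
Interpolation gives $\|r_B\|_{3/2}\leq n^{2/5}E^{7/15}$ and $\|\phi\|_{3/2}\leq\|\phi\|_1^{1/2}\|\phi\|_3^{1/2}$. By \eqref{young}, the last two norms are thus $\lesssim M^{1/3}n^{2/5}E^{7/15}$ and $\lesssim M^{1/6}n^{1/2}|D|^{5/6}$. As $E^{7/6}\lesssim\Delta^2|D|^{7/6}$, we obtain $E^7\lesssim M^{15}Q^{20}n^{-31}$. Finally,
\[(n^4/Q)^9\ll E_2(B)^9\leq E^7E_3(B)^2\lesssim M^{17}Q^{20}n^{-27}.\qedhere\]
\end{proof}

Theorem \ref{thm:inc} will be proved in a nonprincipal ultrapower, indexed by $\mathbb{N}$, of the hereditarily finite sets. Its elements include nonstandard integers, finite fields and polynomials, which obey the same first-order statements as ordinary ones. A polynomial may have infinite degree and infinitely many variables. We call it \emph{standard} if both numbers are ordinary integers. The ultrapower has a definable ordering, so a choice from a definable set can always be made definably.

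Fix an infinite integer $N$. For $M\geq1$ let $\delta(M)\in[0,\infty]$ be the standard part of $\log M/\log N$. For a countable set $\cC$ of parameters containing $N$, the \emph{dimension} of an element $u$ over $\cC$ is
$$\delta(u/\cC)=\inf\{\delta(|E|):u\in E,\ E\text{ definable over }\cC\}.$$
This is Hrushovski's coarse pseudofinite dimension. We need only its two basic properties, for which see \cite{Hr} or \cite[Section 2]{BB}.

\begin{lemma}\label{lem:dim}
We have $\delta(u,v/\cC)=\delta(u/\cC)+\delta(v/\cC,u)$. Every nonempty set $E$ definable over $\cC$ contains an element $u$ with $\delta(u/\cC)=\delta(|E|)$.
\end{lemma}

In particular, adding a parameter of dimension zero changes no dimensions.

Now let $F\in\cC$ be a finite field of the ultrapower, with characteristic $p$. For the letters $w,x,y,z$ only, a subscript will denote a Frobenius conjugate, so that $y_k=y^{p^k}$. Let $h(k)$ be the standard part of $k\log p/\log N$. The \emph{width} of a set $J$ of integers is $\wid(J)=h(\max J-\min J)$, with $\wid(\emptyset)=0$. A family of positive integers $(D_j)_{j\in J}$ is \emph{spaced} if $p^k/(D_jp^j)$ is infinite whenever $j<k$ lie in $J$. As in Stepanov's method, conjugates can often be treated as independent variables.

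\begin{lemma}\label{lem:zero}
Let $y\in F$, and let $Q$ be a polynomial in $(Y_j)_{j\in J}$, possibly vector-valued, which vanishes at $(y_j)_{j\in J}$. Suppose that $J$ and $Q$ are definable over $\cC$. Give $Y_j$ the weight $p^{j-\min J}$, and suppose that $Q$ has weighted degree at most $\Delta$, where $\delta(\Delta)<\delta(y/\cC)$.
\begin{enumerate}
\item[(i)] If $\deg_{Y_j}Q=O(D_j)$ for a spaced family $(D_j)$, then $Q=0$.
\item[(ii)] If $j\in J$ satisfies $p^k\deg Q<p^j$ for all smaller $k\in J$, then $Q_{Y_j}$ vanishes at the same point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_0=\min J$ and substitute $Y_k=U^{p^{k-k_0}}$. If the result were nonzero, its first nonzero coordinate would place $y_{k_0}$ in a definable set of size at most $\Delta$. So it is zero. In (i) the substitution is injective on monomials. For (ii), substitute $Y_k=U^{p^{k-k_0}}$ for $k<j$ and $Y_k=V^{p^{k-j}}$ for $k\geq j$. The result has degree less than $p^{j-k_0}$ in $U$ and vanishes when $V=U^{p^{j-k_0}}$, so it too is zero. Now differentiate in $V$.
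\end{proof}

\section{Proof of Theorem \ref{thm:inc}}

We first show that too many solutions force a polynomial relation of small degree between conjugates of $(x,y)$ and conjugates of $(w,z)$. Differentiating it gives homogeneous relations among boundedly many conjugates. A combinatorial argument then shows that these relations come from a subfield, which contradicts \eqref{hyp}.

Suppose that the theorem fails. An ultraproduct of counterexamples gives $F,A,A_1,\dots,A_4$ for which $N=|A_1||A_2||A_3||A_4|$ is infinite and $\delta(T)>2/3$. Choose a solution $(w,x,y,z)$ of dimension $\delta(T)$ over these data. We regard $P=(x,y)$ as a point on the line $X=zY-w$, which we denote by $\ell=(w,z)$. Put
$$r=\delta(\ell/P)=\delta(z/P),\qquad s=\delta(P/\ell)=\delta(y/\ell).$$
Let $m=\delta(|A_2||A_3|)$. Since $T\leq|A_1||A_4|\min\{|A_2|,|A_3|\}$, we have $m<2/3$, and by symmetry $m>1/3$. Hence $r>2/3-m>0$ and $s>m-1/3>0$. It follows that
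\begin{equation}\label{excess}
\delta(x)+\delta(y)\leq m<r+2s,\qquad\delta(w)+\delta(z)\leq1-m<2r+s.
\end{equation}

Now add to the parameters the countably many elements which are definable both over $P$ and over $\ell$. This leaves $r$ and $s$ unchanged and preserves \eqref{excess}. These parameters are suppressed from now on, so that
\begin{equation}\label{common}
\text{anything definable both over $P$ and over $\ell$ is definable.}
\end{equation}
Put $a=\delta(P)-s=\delta(\ell)-r$ and
$$\mu=\max\{\delta(x)+\delta(y)-\delta(P),\ \delta(w)+\delta(z)-\delta(\ell)\}\geq0.$$
Then
\begin{equation}\label{arange}
\max\{r,s\}\leq a<r+s-\mu.
\end{equation}
The upper bound follows from \eqref{excess}. For the lower bound, any definable set containing $\ell$ contains a line $\ell'$ through $P$ with $\delta(\ell'/P,\ell)\geq r$. The lines $\ell$ and $\ell'$ are distinct and so determine $P$, whence $\delta(\ell'/\ell)\geq r+s$. Thus $\delta(\ell)\geq r+s$, and symmetrically $\delta(P)\geq r+s$.

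\subsection{An auxiliary polynomial: two cases}

Let $I$ and $J$ be sets of integers, with every element of $I$ smaller than every element of $J$. We use the variables
$$\bV=((W_i,Z_i)_{i\in I},(X_j,Y_j)_{j\in J}),\qquad\bY=(Y_j)_{j\in J},\qquad\bZ=(Z_i)_{i\in I},$$
and write $\bv,\by,\bz$ for the corresponding tuples of conjugates. The indices $i$ and $j$ always lie in $I$ and $J$ respectively. A polynomial $Q$ has two restrictions, given by the substitutions
\begin{align*}
Q^\ell&:\quad W_i=w_i,\quad Z_i=z_i,\quad X_j=z_jY_j-w_j,\\
Q^P&:\quad X_j=x_j,\quad Y_j=y_j,\quad W_i=y_iZ_i-x_i.
\end{align*}

\begin{lemma}\label{lem:aux}
There are definable $I$, $J$ and a nonzero definable polynomial $H(\bV)$ such that $H(\bv)=0$ and
$$\wid(I)<r,\qquad\wid(J)<s,\qquad\wid(I\cup J)<r+s-\mu.$$
Its degree in the pair of variables with index $k$ is at most $D_k$, where $(D_k)_{k\in I\cup J}$ is spaced and $\delta(\sum D_k)=0$.
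\end{lemma}

\begin{proof}
\textbf{Case 1}: Suppose $\delta(p)=0$.

By \eqref{arange} there are positive rationals $r'<r-\mu$ and $s'<s$ with $r'+2s'>a+s$. Let $D=p^u$ be the least power of $p$ exceeding $\log N$, and put $D_k=\lfloor D/\log D\rfloor$. Let $I$ consist of the first $\lfloor r'\log_DN\rfloor$ positive multiples of $u$, and $J$ of the next $\lfloor s'\log_DN\rfloor$. A polynomial with these degrees has $N^{2r'+2s'+o(1)}$ coefficients. For one point $P'$, the identity $H^{P'}=0$ imposes at most $N^{r'+o(1)}$ linear conditions. Since $\delta(P)=a+s<r'+2s'$, some nonzero $H$ satisfies them for every $P'$ in a definable set containing $P$.

\medskip
\textbf{Case 2}: Suppose $\delta(p)>0$.

Here we start from a polynomial of large degree and use it to produce a standard one. The initial polynomial, and the way in which it acquires high multiplicity, are adapted from Lewko \cite{Le}.

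\emph{Step 1: two vanishing principles.} Choose rationals $r',a'$, neither an integer multiple of $\delta(p)$, with
$$0<r'<r,\qquad a+r-r'<a'<\min\{r'+s,\,r+s-\mu\}.$$
Let $I=\{k\geq0:h(k)<r'\}$ and $J=\{k:r'<h(k)<a'\}$. These are ordinary finite sets. Put $R=\lfloor N^{r'}\rfloor$ and
$$D_k=\lfloor\min\{p/\log N,N^{a'}/p^k\}\rfloor,\qquad D_i'=\lfloor\min\{p/\log N,R/p^i\}\rfloor.$$
Both families are spaced, $\delta(\prod_{I\cup J}D_k)=a'$ and $\delta(\prod_ID'_i)=r'$.

Take new variables $\xi=(\xi_i)_{i\in I}$. Call $Q(\bV,\xi)$ \emph{admissible} if it can be written with degree $O(D_i)$ in the pair $(\xi_iZ_i-W_i,\xi_i)$, degree $O(D_i')$ in $Z_i$, and degree $O(D_j)$ in $(X_j,Y_j)$. Differentiation in $\bV$ increases none of these degrees, and $\partial/\partial\xi_i$ preserves admissibility. Let $\cR$ be the ring of definable admissible polynomials, and write $\overline Q=Q(\bv,\xi)$. Expand
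$$Q^P=\sum_{\bfm}Q_{\bfm}(\bZ)\prod_i(\xi_i-y_i)^{m_i},$$
so that the $Q_{\bfm}(\bz)$ are the Taylor coefficients of $\overline Q$. The weight of $\bfm$ is $\sum m_ip^i$, and a term is \emph{low} if its weight is less than $R$.

\begin{enumerate}
\item[(A)] If $Q$ is admissible and definable over $P$, and $\overline Q$ has no low term, then $Q_{\bfm}=0$ for all low $\bfm$.
\item[(B)] If $Q$ is admissible and definable over $\ell$, and $\overline Q$ has no term of weight less than $R/2$, then $Q^\ell=0$.
\end{enumerate}

For (A), note that $\xi_iZ_i-W_i$ restricts to $x_i+(\xi_i-y_i)Z_i$. So a low coefficient $Q_{\bfm}$ has degree $O(D_i')$ in $Z_i$, and Lemma \ref{lem:zero}(i) applies because $r'<r$. For (B), substitute $\xi_i=U^{p^i}$ and $Y_j=U^{p^j}$ in $Q^\ell$. The result has degree $O(N^{a'})$. Since $p^j>R$, it vanishes to order at least $R/2$ at $y$. A nonzero polynomial of this degree has $O(N^{a'-r'})$ such roots, whereas $a'-r'<s$. So the result is zero, and hence so is $Q^\ell$.

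\emph{Step 2: gradients.} Let $\nabla$ denote the gradient in $\bV$. We claim that some $Q\in\cR$ has $\overline Q=0$ and $\overline{\nabla Q}\neq0$. An admissible polynomial has $N^{2a'+r'+o(1)}$ coefficients, and vanishing on one line imposes at most $N^{a'+o(1)}$ conditions. As $\delta(\ell)=a+r<a'+r'$, there is a nonzero $Q_0\in\cR$ with $Q_0^\ell=0$. Its degree in each variable is less than $p$, so some derivative in $\bV$ has $(\partial^{\bfn}Q_0)^\ell\neq0$. Let $\bfn$ be the lexicographically first such multi-index. Let $\bfn'$ be the first for which $(\partial^{\bfn'}Q_0)^P$ has a low term. By (B), $\bfn'$ exists and $\bfn'\leq\bfn$. By (A), $\bfn\leq\bfn'$. So $\bfn$ is definable, by \eqref{common}. Lowering one of its entries by $1$ proves the claim.

Next, every $Q\in\cR$ with $\overline Q=0$ satisfies
\begin{equation}\label{contact}
\overline{Q_{Y_j}}+z_j\overline{Q_{X_j}}=0,\qquad\overline{Q_{Z_i}}+y_i\overline{Q_{W_i}}=0.
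\end{equation}
The first identity holds because $Q^\ell=0$, by (B). For the second put $Q_1=Q_{Z_i}$ and $Q_2=Q_{W_i}$. By (A), $\overline{Q_1}+y_i\overline{Q_2}$ has no low term. Hence, for $k\in I$, the Wronskian of $\overline{Q_1}$ and $\overline{Q_2}$ in $\xi_k$ has no term of weight less than $R-p^k$. It vanishes by (B). All degrees are less than $p$, so $\overline{Q_1}$ and $\overline{Q_2}$ are linearly dependent over $F$. Thus $\overline{Q_1}+y_i\overline{Q_2}$ is a scalar multiple of one of them, and (B) shows that it is zero.

\emph{Step 3: derivations.} Let $\LL$ be the fraction field of $\{\overline Q:Q\in\cR\}$, and let $\KK=\LL\cap F$. As all degrees are less than $p$, the field $\KK$ is the common kernel of the $\partial/\partial\xi_i$ in $\LL$. It contains the entries of $\bv$. As an ordinary field it has characteristic zero, because $p$ is infinite.

The $\LL$-span of $\{\overline{\nabla Q}:Q\in\cR,\ \overline Q=0\}$ is stable under the $\partial/\partial\xi_i$, so its reduced echelon basis has entries in $\KK$. Let $\cT$ be the space of vectors over $\KK$ orthogonal to it. Each $\theta\in\cT$ defines a derivation $\overline Q\mapsto\theta\cdot\overline{\nabla Q}$ of $\LL$. This commutes with the $\partial/\partial\xi_i$, and so preserves $\KK$. Second derivatives cancel in a commutator, so $\cT$ is closed under brackets. For $u\in\KK$, let $du$ be the linear form $\theta\mapsto\theta u$ on $\cT$.

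By \eqref{contact}, the vectors
$$\partial_j=\partial/\partial Y_j+z_j\,\partial/\partial X_j,\qquad\partial_i=\partial/\partial Z_i+y_i\,\partial/\partial W_i$$
lie in $\cT\otimes_{\KK}F$, and so give derivations $\KK\to F$. We claim:

\begin{enumerate}
\item[(C)] An element $u\in\KK$ is killed by all the $\partial_i$ if and only if it is definable over $P$. It is killed by all the $\partial_j$ if and only if it is definable over $\ell$.
\end{enumerate}

Write $\overline Q=u\overline{Q'}$ with $\overline{Q'}\neq0$. By (B) there is a first low $\bfm$ with $Q'_{\bfm}\neq0$, and $Q'_{\bfm}(\bz)\neq0$ by Lemma \ref{lem:zero}(i). Let $g=Q_{\bfm}/Q'_{\bfm}$. Compare coefficients in $\overline Q=u\overline{Q'}$ and in its image under $\partial_i$. This gives $u=g(\bz)$ and $\partial_iu=g_{Z_i}(\bz)$. By Lemma \ref{lem:zero}(i), both conditions in the first sentence of (C) say that $g$ is constant. The second sentence is proved in the same way, using the coefficients of $Q^\ell$ and $(Q')^\ell$ as polynomials in $\xi$.

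\emph{Step 4: a stable subfield.} By Step 2, the differentials of the entries of $\bv$ are linearly dependent over $\KK$, and every relation among them has the form
\begin{equation}\label{relation}
\sum_ib_i(dw_i-y_i\,dz_i)-\sum_jb_j(dx_j-z_j\,dy_j)=0.
\end{equation}
Fix a nonzero relation with minimal support $B$. Its coefficients lie in $\KK$, so $w_k,x_k,y_k,z_k\in\KK$ and $\partial_k\in\cT$ for all $k\in B$. Since $w_k+x_k=y_kz_k$, the relation reads $\sum_Bb_k(dw_k-y_k\,dz_k)=0$.

Let $\KK_\ell$ be the field of those $u\in\KK$ for which $du$ lies in the span of $\{dw_k,dz_k:k\in B\}$. Choose a basis $du_1,\dots,du_e$ of the span from among these forms, and choose $\theta_1,\dots,\theta_e\in\cT$ dual to it. If $\theta\in\cT$ kills $u_1,\dots,u_e$, then so does $[\theta,\theta_m]$. Hence $\theta\theta_mu=0$ for $u\in\KK_\ell$. It follows that
\begin{equation}\label{cartan}
du=\sum_m(\theta_mu)\,du_m\quad\text{with }\theta_mu\in\KK_\ell\qquad(u\in\KK_\ell).
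\end{equation}
So the space of relations $\sum_B(\gamma_k\,dw_k-\beta_k\,dz_k)=0$ has a basis over $\KK_\ell$. Those with $\beta_j=y_j\gamma_j$ for all $j\in B\cap J$ are relations among the differentials of $\bv$. By \eqref{relation} and minimality they are multiples of the fixed one. Therefore the $y_k$ and $b_k/b_{k'}$, for $k,k'\in B$, lie in
$$\MM_\ell=\KK_\ell(y_j:j\in B\cap J).$$
By (C), each $\partial_j$ kills $\KK_\ell$. It acts on $\MM_\ell$ as $\partial/\partial y_j$ if $j\in B$, and as zero otherwise. For $i,j\in B$, evaluate the fixed relation on $[\partial_j,\partial_i]$. Using (C) and $\partial_iw_k=y_k\partial_iz_k$, we get
$$0=\sum_Bb_k(\partial_jy_k)(\partial_iz_k)=b_i\,\partial_jy_i+b_j\,\partial_iz_j.$$
So $\partial_iz_k$ and $\partial_iw_k$ lie in $\MM_\ell$ for all $k\in B$. By \eqref{cartan}, $\partial_i$ preserves $\MM_\ell$.

Define $\MM_P$ symmetrically and let $\MM=\MM_\ell\cap\MM_P$. This field contains the tuple $\bv_B$ of entries of $\bv$ with index in $B$. It is preserved by $\partial_k$ for $k\in B$, and killed by the other $\partial_k$. For $u\in\MM$, the series $\exp(t\partial_k)u$ is obtained by translating one argument of a standard rational function. Thus it lies in $\MM[[t]]\cap\KK(t)\subset\MM(t)$.

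\emph{Step 5: a standard relation.} For a word $k_1\dots k_n$ in $B$, consider the homomorphism
$$\Phi=\exp(t_1\partial_{k_1})\cdots\exp(t_n\partial_{k_n}):\KK\to\KK[[t_1,\dots,t_n]].$$
It maps $\MM$ into $\MM(t_1,\dots,t_n)$. We have $\partial\Phi/\partial t_m=\Phi\circ\theta$, where $\theta$ is a power series whose coefficients are multiples of iterated brackets of the $\partial_k$. These coefficients lie in $\cT$. So $\Phi$ carries \eqref{relation} to a nontrivial linear relation between the rows of the Jacobian matrix of $\Phi(\bv_B)$. By the Jacobian criterion in characteristic zero, the standard polynomials over $\MM$ which vanish at $\Phi(\bv_B)$ form a nonzero prime ideal.

The ideal of a concatenation lies in the ideal of each part, and chains of prime ideals have bounded length. Hence there is a smallest such ideal $\mathfrak p\neq0$. A polynomial $\sum_eu_e\bV_B^e$ belongs to $\mathfrak p$ precisely when $\sum_eu_e\,\mathcal D(\bv_B^e)=0$ for every product $\mathcal D$, possibly empty, of the $\partial_k$ with $k\in B$. Thus $\mathfrak p$ is preserved by applying any $\partial_k$ to the coefficients. Take a nonzero $H\in\mathfrak p$ with as few terms as possible and with one coefficient equal to $1$. Then every $\partial_k$ kills its coefficients, which are therefore definable by (C) and \eqref{common}. Since $H$ is standard and $p$ is infinite, the lemma holds with each $D_k$ replaced by $\deg H$.
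\end{proof}

\subsection{Reduction to boundedly many conjugates}

Starting from Lemma \ref{lem:aux}, repeat the following moves, in a fixed order of preference, for as long as possible.
\begin{itemize}
\item If a first partial derivative of $H$ is a nonzero polynomial vanishing at $\bv$, replace $H$ by it.
\item If the pair with index $k$ occurs, but only through $p$th powers, replace those powers by the variables with index $k+1$, with degree bound $\lfloor D_k/p\rfloor$.
\end{itemize}
Then discard the indices which no longer occur. There are at most $\sum D_k$ moves. The degrees stay spaced and the widths do not increase.

The outcome is still definable. Indeed, run the procedure with the test $Q^\ell=0$ in place of $Q(\bv)=0$. This run is definable over $\ell$ and makes $N^{o(1)}$ tests. So each tested polynomial is definable over $\ell$ and a parameter of dimension zero. By Lemma \ref{lem:zero}(i) the two tests agree on it, and so the two runs coincide. The same holds for $P$, and \eqref{common} applies.

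By Lemma \ref{lem:zero}(i) we have $H^\ell=H^P=0$. Hence $H_{Y_j}+z_jH_{X_j}$ and $H_{Z_i}+y_iH_{W_i}$ vanish at $\bv$. Since no move is possible, the polynomials
$$c_i(\bY)=(H_{W_i})^\ell,\qquad c_j(\bY)=(H_{X_j})^\ell$$
are all nonzero at $\by$. Moreover
\begin{equation}\label{psichi}
y_i=\psi_i(\by),\quad z_j=\chi_j(\bz),\quad\text{where}\quad\psi_i=-\frac{(H_{Z_i})^\ell}{(H_{W_i})^\ell},\quad\chi_j=-\frac{(H_{Y_j})^P}{(H_{X_j})^P}.
\end{equation}
As $r,s>0$, neither $I$ nor $J$ is empty. Applied to the nontrivial relations \eqref{psichi}, Lemma \ref{lem:zero}(i) shows that $h(\max J-i)\geq s$ and $h(j-\min I)\geq r$ for all $i$ and $j$. Since $\wid(I\cup J)<r+s-\mu$, there is a real $\eps>0$ with
\begin{equation}\label{widths}
\wid(I)<r-\mu-4\eps,\qquad\wid(J)<s-\mu-4\eps.
\end{equation}
Write $\psi_{ij}=(\psi_i)_{Y_j}(\by)$ and $\chi_{ji}=(\chi_j)_{Z_i}(\bz)$. Then
\begin{equation}\label{sym}
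c_i(\by)\psi_{ij}=c_j(\by)\chi_{ji},
\end{equation}
since both sides equal $-(\partial_{Y_j}+z_j\partial_{X_j})(\partial_{Z_i}+y_i\partial_{W_i})H$ at $\bv$. Call $i$ and $j$ \emph{adjacent} if this number is nonzero.

Call $k\in I$ \emph{exposed} if $h(k-k')\geq\eps$ for all smaller $k'\in I$, and similarly for $J$. The exposed indices form a nonempty set of ordinary finite size. This set is closed under adjacency. For suppose that $j$ is exposed and $i$ is not, so that $h(i-i')<\eps$ for some $i'<i$ in $I$. Then $\psi_i-\psi_{i'}^{p^{i-i'}}$ vanishes at $\by$. After clearing denominators, Lemma \ref{lem:zero}(ii) gives $\psi_{ij}=0$. The argument with $I$ and $J$ interchanged is the same.

Let $C$ be a connected component of the set of exposed indices. Its elements have dimension zero, and we add them to the parameters. We shall not use \eqref{common} again. The next lemma is where the Cartesian product structure enters, through $\mu$.

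\begin{lemma}\label{lem:split}
For $i\in C\cap I$, the following are identities in $\bY$:
$$y_ic_i=\sum_{j\in C\cap J}\chi_{ji}\,y_jc_j,\qquad\psi_ic_i=\sum_{j\in C\cap J}\chi_{ji}\,Y_jc_j.$$
\end{lemma}

\begin{proof}
Put $\zeta_k=Z_k$ for $k\in I$ and $\zeta_k=\chi_k(\bZ)$ for $k\in J$. In the definition of $H^\ell$, replace each $w_k$ by $y_k\zeta_k-x_k$ and each $z_k$ by $\zeta_k$. The coefficients of the resulting polynomial in $\bY$ are rational functions of $\bZ$ which vanish at $\bz$. Their family is definable over $P$, and has total degree $N^{o(1)}$ after clearing denominators. Lemma \ref{lem:zero}(ii) lets us differentiate in $Z_i$, which gives
\begin{equation}\label{rotate}
(\psi_i-y_i)c_i=\sum_{j\in C\cap J}\chi_{ji}(Y_j-y_j)c_j.
\end{equation}
It remains to prove the first identity of the lemma.

Take a definable set $S\ni z$ with $\delta(|S|)\leq\delta(z)+\eps$. Let $S_w$ be the set of $z'\in S$ with $H^{(w,z')}=0$. For $z'\in S_w$, define $c'_k(\bY)$ as $c_k$ was defined, but using the line $(w,z')$. Call $z'$ an \emph{exception} for a vector $v\in F^C$ if $\sum_Cv_kc'_k$ is not the zero polynomial. Let $v$ have the entry $y_i$ at $i$, the entry $-\chi_{ji}y_j$ at each $j\in C\cap J$, and zeros elsewhere. We must show that $z$ is not an exception for $v$.

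Suppose that $z'\in S_w$ has $\delta(z'/P,\ell)\geq\delta(z)-\mu-2\eps$. Then
$$\delta(z/P,z')=r+\delta(z'/P,\ell)-\delta(z'/P)\geq r-\mu-3\eps>\wid(I).$$
So we may repeat the argument above over $(P,z')$. This time we replace $w_k$ by $y_k\zeta_k-x_k$ in the definition of $H^{(w,z')}$ and leave $z'_k$ fixed. The derivative in $Z_i$ is $\sum_Cv_kc'_k$, so $z'$ is not an exception for $v$.

Choose a rational $\theta$ with $\delta(z/w)-2\eps<\theta<\delta(z/w)$. Since $\delta(z/w)\geq\delta(z)-\mu$, the previous paragraph and Lemma \ref{lem:dim} show that $v$ has at most $N^\theta$ exceptions. The span of all vectors with at most $N^\theta$ exceptions has a basis of such vectors, each definable over $w$. As $\theta<\delta(z/w)$, the element $z$ is an exception for none of the basis vectors. Hence it is not an exception for $v$.
\end{proof}

Since $y_ic_i\neq0$, each $i\in C\cap I$ has a neighbour. Lemma \ref{lem:split} also holds with points and lines interchanged. So $C$ meets both $I$ and $J$, and
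\begin{equation}\label{widthC}
0<r\leq\wid(C)<r+s.
\end{equation}

Let $F_\ell$ and $F_P$ be the fields of elements of $F$ definable over $\ell$ and over $P$. They are perfect. From now on, field extensions and finite sets are understood in the ordinary sense. For finite sets $K\subset E$ of definable integers, write $y_E=(y_k)_{k\in E}$ and $z_E=(z_k)_{k\in E}$, and put
\begin{align*}
f(E)&=\trdeg(F_\ell(y_E)/F_\ell)+\trdeg(F_P(z_E)/F_P),\\
g(E/K)&=\dim\Omega_{F_\ell(y_E)/F_\ell(y_K)}+\dim\Omega_{F_P(z_E)/F_P(z_K)},
\end{align*}
where $\Omega$ denotes K\"ahler differentials. Define $f^*$ like $f$, but with $\lambda y_E$ and $\lambda z_E$, where $\lambda$ is transcendental over $F$. The functions $f\leq f^*$ are monotone and submodular. Also $g(E/\emptyset)=f(E)$ and
\begin{equation}\label{gsub}
g(E\cup E'/K)\leq g(E/K)+g(E'/E\cap E').
\end{equation}
Definable powers of Frobenius preserve $F_\ell$ and $F_P$, so all three functions are invariant under translation by definable integers.

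\begin{lemma}\label{lem:ranks}
We have $f(C)=f^*(C)=|C|$, and $f(K)\geq|K|+1$ for every nonempty proper subset $K$ of $C$. Moreover $g(K/K')=f(K)-f(K')$ whenever $K'\subset K\subset C$.
\end{lemma}

\begin{proof}
Let $\cU\subset F^C$ be spanned by the coefficients of the vector-valued polynomial $(c_k)_{k\in C}$. Let $\cU'$ be spanned by those of the vector with entries $\psi_ic_i$ and $Y_jc_j$. Both spaces have bases over $F_\ell$. By Lemma \ref{lem:split} and \eqref{sym}, every $(\gamma,\beta)\in\cU\times\cU'$ satisfies
\begin{equation}\label{linear}
\beta_i-\psi_i\gamma_i=\sum_{j\in C\cap J}\frac{c_i\,(\psi_i)_{Y_j}}{c_j}(\beta_j-Y_j\gamma_j)\qquad(i\in C\cap I)
\end{equation}
at $\bY=\by$. Applying Lemma \ref{lem:zero}(i) to a basis over $F_\ell$ shows that \eqref{linear} holds identically in $\bY$.

Suppose that $\beta_j=y_j\gamma_j$ for all $j\in C\cap J$. Then \eqref{linear} gives $\beta_i=y_i\gamma_i$. Its derivative in $Y_j$ at $\by$ gives $\gamma_i/c_i(\by)=\gamma_j/c_j(\by)$ for adjacent $i$ and $j$. As $C$ is connected, these $\sigma=|C\cap J|$ linear equations have just one solution in $\mathbb P(\cU\times\cU')$, namely
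$$\nu=[\gamma:\beta],\qquad\gamma_k=c_k(\by),\quad\beta_k=y_kc_k(\by).$$
So this projective space has dimension at most $\sigma$, and
$$F_\ell(y_{C\cap J})=F_\ell(\nu)=F_\ell(y_C).$$
By Lemma \ref{lem:zero}(i), the entries of $y_{C\cap J}$ are algebraically independent over $F_\ell$. Thus the dimension is exactly $\sigma$, and $\nu$ is a generic point over $F_\ell$.

The tuple $\lambda y_C$ is a rational function over $F_\ell$ of the point $[\gamma:\lambda\beta]$, which lies in the same projective space. So it has transcendence degree at most $\sigma$. Together with the symmetric statement for $z_C$, this gives $f(C)=f^*(C)=|C|$.

The fibres of the map $[\gamma:\beta]\mapsto(\beta_k/\gamma_k)_{k\in K'}$ are cut out by linear equations. So $F_\ell(y_C)$ is purely transcendental over $F_\ell(y_{K'})$, and its subfield $F_\ell(y_K)$ is separable over $F_\ell(y_{K'})$. The same holds for $z$, and the formula for $g$ follows.

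Finally, by Lemma \ref{lem:zero}(i), the rational function which expresses $y_i$ in terms of $y_{C\cap J}$ is $\psi_i$, and likewise for $\chi_j$. Bounding transcendence degrees below by Jacobian ranks, we obtain
$$f(K)\geq|K\cap J|+\rank(\psi_{ij})_{i\in K,\,j\in C\setminus K}+|K\cap I|+\rank(\chi_{ji})_{j\in K,\,i\in C\setminus K}.$$
If $\emptyset\neq K\neq C$, one of the two matrices is nonzero because $C$ is connected.
\end{proof}

\subsection{Finding the subfield}

The remaining argument is modelled on the versions of Kneser's theorem for field extensions \cite{HLX} and for products of codes \cite{MZ}.

Translate $C$ so that $\min C=0$, and let $\Gamma$ be the ordinary group which it generates. Let $\Gamma_0$ consist of those $k\in\Gamma$ for which $p^{|k|}$ is an ordinary integer. Then $\overline\Gamma=\Gamma/\Gamma_0$ is a finitely generated ordered group, so $\overline\Gamma\cong\mathbb Z^d$ for some $d$. The functions $f$ and $h$ descend to $\overline\Gamma$. The set $C$ maps injectively to $\overline\Gamma$, because $(D_k)$ is spaced, and we use the same letter for its image. Our aim is to show that $d=1$ and $\Gamma_0=0$.

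Identify a finite set $\Theta\subset\overline\Gamma$ with the family of translates $C+\theta$, $\theta\in\Theta$. Call it \emph{connected} if the intersection graph of these translates is connected. Put
$$e(\Theta)=|C+\Theta|-|\Theta|+1-f(C+\Theta).$$
A \emph{lift} of $\Theta$ is a section of $\Gamma\to\overline\Gamma$ over $C+\Theta$ which takes each $C+\theta$ to a translate of $C$ in $\Gamma$.

\begin{lemma}\label{lem:glue}
If $\Theta$ is connected, then $e(\Theta)\geq0$. If also $e(\Theta)=0$, then $\Theta$ has a lift.
\end{lemma}

\begin{proof}
Remove the highest translate $C'$ from the family. Let $\Theta_1,\Theta_2,\dots$ be the components of what remains, and put $E_m=C+\Theta_m$ and $K_m=E_m\cap C'$. The $E_m$ are disjoint, and each $K_m$ is nonempty and omits $\max C'$. Submodularity gives $f(C+\Theta)\leq|C|+\sum_m(f(E_m)-f(K_m))$, that is,
\begin{equation}\label{defect}
e(\Theta)\geq\sum_m\big(e(\Theta_m)+f(K_m)-|K_m|-1\big).
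\end{equation}
The first assertion follows from Lemma \ref{lem:ranks} by induction on $|\Theta|$.

Call a nonempty set $K\subset\overline\Gamma$ \emph{narrow} if $\max K-\min K<\max C$. We claim that if a connected $\Theta$ has a lift, which we use to view $E=C+\Theta$ inside $\Gamma$, then
\begin{equation}\label{narrow}
g(E/K)\leq|E\setminus K|-|\Theta|\qquad\text{for every narrow }K\subset E.
\end{equation}
For one translate this follows from Lemma \ref{lem:ranks}. In general $K$ omits $\max E$ or $\min E$. Suppose that it omits $\max E$; in the other case remove the lowest translate instead. Adjoin to $K$ first those $E_m$ which meet it, then $C'$, and then the other $E_m$. Each set meets the union of its predecessors in a narrow set. So \eqref{narrow} follows from \eqref{gsub} and induction.

Now suppose that $e(\Theta)=0$. By \eqref{defect}, $e(\Theta_m)=0$ and $f(K_m)=|K_m|+1$ for each $m$. By induction $\Theta_m$ has a lift. Then $K_m$ is lifted in two ways: by $k\mapsto k^\sharp$ inside $E_m$, and by $k\mapsto k^\flat$ inside a lift of $C'$. It suffices to show that $k^\flat-k^\sharp$ is constant on $K_m$, since the lifts of the $\Theta_m$ can then be translated to agree with that of $C'$.

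Translate the lift of $C'$ so that $k^\flat\geq k^\sharp$ on $K_m$, with equality precisely on a nonempty set $K'$. Suppose that $K''=K_m\setminus K'$ is nonempty. Then $\Gamma_0\neq0$, so $p$ is an ordinary prime. For $k\in K''$, the element $y_{k^\flat}$ is a $p$th power in $F_\ell(y_{E_m})$, so its differential there is zero. The same holds for $z_{k^\flat}$. Consider the span of $\{dy_k:k\in K'\}$ in $\Omega_{F_\ell(y_{E_m})/F_\ell}$, and the corresponding span for $z$. Their dimensions therefore sum to at most
$$g\big(K_m^\flat/(K'')^\flat\big)=f(K_m)-f(K'')\leq|K'|,$$
by Lemma \ref{lem:ranks}. Hence
$$g(E_m/K')\geq f(E_m)-|K'|=|E_m\setminus K'|-|\Theta_m|+1,$$
which contradicts \eqref{narrow}.
\end{proof}

\begin{lemma}\label{lem:cyclic}
We have $\Gamma=\tau\mathbb Z$ for some $\tau$ with $h(\tau)>0$. If $\max C=\alpha\tau$, then $f^*(E)\leq\alpha+1$ for every finite $E\subset\Gamma$.
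\end{lemma}

\begin{proof}
Write $\omega=\wid(C)$. Choose coordinates on $\overline\Gamma\cong\mathbb Z^d$ so that $h$ takes a value $\eta>0$ on the first basis vector. Put
$$\Pi_n(u,v)=\{k\in\overline\Gamma:u\leq h(k)<v,\ |k_2|,\dots,|k_d|\leq n\}.$$
Since $C-C$ generates $\overline\Gamma$, any two lattice points are joined by a chain of overlapping translates of $C$ which stays within a bounded distance of the segment between them. So there is an integer $b$, independent of $n,u,v$, such that $\Pi_n(u,v)$ lies in a single component $\Theta$ of $\Theta^+=\Pi_{n+b}(u-b,v+b)$. We may also assume that $b$ bounds the coordinates of $C$. Every other component covers at least as many points as it has translates, so
\begin{equation}\label{upper}
|C+\Theta|-|\Theta|\leq|\Pi_{n+2b}(u-b,v+b+\omega)|-|\Theta^+|.
\end{equation}
By Lemma \ref{lem:zero}(i), the conjugates of $y$ indexed by a finite subset of $\overline\Gamma$ of width less than $s$ are algebraically independent over $F_\ell$. The same holds for $z$, $r$ and $F_P$. Thus, if $v\geq u+r+s$,
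\begin{equation}\label{lower}
f(C+\Theta)\geq|\Pi_n(u,u+r)|+|\Pi_n(u,u+s)|.
\end{equation}
Combine \eqref{upper} and \eqref{lower} with $e(\Theta)\geq0$, take $v=u+r+s$, and average over $u\in[0,\eta]$. The mean size of $\Pi_n(u+u_1,u+u_2)$ is $(2n+1)^{d-1}(u_2-u_1)/\eta$. If $d\geq2$, dividing by $n^{d-1}$ and letting $n\to\infty$ gives $r+s\leq\omega$. This contradicts \eqref{widthC}, so $d=1$.

Now $\overline\Gamma=\mathbb Z$ and $\omega=\alpha\eta$, where $\alpha$ is the largest element of $C$ in $\mathbb Z$. Take $v=-u$ to be a large multiple of $\eta$. Then \eqref{upper} gives $|C+\Theta|-|\Theta|\leq\alpha$, while \eqref{lower} gives $f(C+\Theta)\geq(r+s)/\eta>\alpha$. So $e(\Theta)=0$, and $\Theta$ has a lift.

Any $k\in\Gamma_0$ is a sum of elements of $C-C\subset\Gamma$. The images of its partial sums form a closed walk in $\mathbb Z$. For large $v$, each step of the walk lies within a translate belonging to $\Theta$, so it lifts to the corresponding summand. The lifted walk is closed, and hence $k=0$. Thus $\Gamma=\overline\Gamma$ is cyclic.

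By Lemma \ref{lem:ranks}, the proof that $e(\Theta)\geq0$ applies equally to $f^*$. It gives $f^*(C+\Theta)\leq\alpha+1$, and $C+\Theta$ contains any given finite set once $v$ is large.
\end{proof}

We can now finish. Let $q=p^\tau$ and $\eta=\delta(q)$, so that $\wid(C)=\alpha\eta$. Let
$$G=\{t\in F:t^q=t\},$$
which is a subfield with $|G|\leq q$. Put $u=y^{q-1}$. Let $\sigma$ be the transcendence degree of $u,u^q,u^{q^2},\dots$ over $F_\ell$, and define $\rho$ in the same way from $z^{q-1}$ and $F_P$. These elements are the ratios of consecutive terms of $y,y^q,y^{q^2},\dots$. So $f^*(\{0,\tau,\dots,n\tau\})=\sigma+\rho+2$ for large $n$, and Lemma \ref{lem:cyclic} gives $\sigma+\rho\leq\alpha-1$.

The elements $u,u^q,\dots,u^{q^\sigma}$ satisfy a nonzero standard polynomial over $F_\ell$. By Lemma \ref{lem:zero}(i), $\delta(u/\ell)\leq\sigma\eta$. The set
$$\{t\in A:(t/z)^{q-1}=u\}=A\cap yzG$$
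is definable over $(\ell,u)$ and contains $yz$. By \eqref{hyp} it has at most $q^{1/2}$ elements. Hence
$$s=\delta(u/\ell)+\delta(y/\ell,u)\leq(\sigma+\tfrac12)\eta.$$
Symmetrically $r\leq(\rho+\frac12)\eta$. Therefore $r+s\leq\alpha\eta=\wid(C)$, which contradicts \eqref{widthC}. This proves Theorem \ref{thm:inc}. \qed

\section{Proof of Theorem \ref{thm:main}}

We follow Shakan's decomposition \cite{Sh}; see also \cite{Bl,Le}. Let $n=|A|$, which we may assume is at least $4$. Write $\|\cdot\|_+$ and $\|\cdot\|_\times$ for the quantity $\|\cdot\|$ in the groups $F$ and $F^*$.

Suppose that $A'\subset A$ has $\|A'\|_+>n^{1/2}$, and let $A_1,A_2$ be an extremal pair. Recall that $|A_1||A_2|\leq n^6$. Dyadic pigeonholing gives $u\geq1$ and a nonempty set $S\subset A'$, each of whose elements has at least $u$ representations in $A_1+A_2$, with
$$u|S|\gtrsim n^{1/2}(|A_1||A_2|)^{2/3}.$$
Let $A_3,A_4$ be extremal for $\|S\|_\times$, so that $|A_3||A_4|\leq n^6$. Theorem \ref{thm:inc} gives
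$$u\,\|S\|_\times(|A_3||A_4|)^{2/3}\lesssim(|A_1||A_2||A_3||A_4|)^{2/3},$$
and hence $\|S\|_\times\lesssim|S|n^{-1/2}$.

Starting from $A'=A$, remove such sets $S$ until $\|A'\|_+\leq n^{1/2}$. By subadditivity, $\|A\setminus A'\|_\times\lesssim n^{1/2}$. One of $A'$ and $A\setminus A'$ has at least $n/2$ elements. Applying Lemma \ref{lem:cushman} to it, in the appropriate group, we conclude that
$$\max\{|A+A|,|A\cdot A|\}^{29}\gtrsim n^{63-51/2}=n^{75/2}.$$
This proves Theorem \ref{thm:main}. \qed

\end{document}
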